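\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\hi}{hi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{On the Erd\H{o}s--Neumann-Lara Conjecture: Graphs of Large\\ Chromatic Number and Dichromatic Number at Most Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

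\begin{abstract}
Erd\H{o}s and Neumann-Lara conjectured in 1979 that every graph of sufficiently large chromatic number has an orientation of large dichromatic number. A fractional version was later proved by Mohar and Wu. In this paper, we disprove the conjecture. We construct triangle-free graphs of arbitrarily large chromatic number with the following properties:
\begin{itemize}
\item Every orientation contains an acyclic vertex set whose deletion leaves a graph of circular chromatic number at most $2+\varepsilon$.
\item In particular, every orientation has dichromatic number at most $4$.
\end{itemize}
The graphs are built layer by layer, together with a list of maps which contains, for every orientation, a \emph{circular homomorphism} to one fixed digraph. The list is selected by a hat guessing strategy. The lower bound on the chromatic number combines a junta theorem with the Borsuk--Ulam theorem.
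\end{abstract}

All graphs in this paper are finite and simple. A \emph{$K$-colouring} of a graph is a proper vertex colouring with colours from $[K]:=\{1,\ldots,K\}$. A vertex set of a digraph is \emph{acyclic} if it spans no directed cycle. We write $S(G)$ for the digraph in which every edge of the graph $G$ is replaced by two opposite arcs. The elements of $\Z_p$ are represented by $0,\ldots,p-1$, and $\dist_p(x,y):=\min\{|x-y|,p-|x-y|\}$.

The following parameter goes back to \cite{erdos} and \cite{NL}.

\begin{definition}
The \emph{dichromatic number} $\vec\chi(D)$ of a digraph $D$ is the least number of acyclic sets covering $V(D)$. For a graph $G$, we let $\vec\chi(G)$ be the maximum of $\vec\chi(D)$ over all orientations $D$ of $G$.
\end{definition}

Allowing fractional covers by acyclic sets gives the \emph{fractional dichromatic number} $\vec\chi_f$.

\paragraph{The Erd\H{o}s--Neumann-Lara Conjecture}
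Independent sets are acyclic in every orientation, so $\vec\chi(G)\le\chi(G)$. One of the oldest problems on digraph colourings asks for a converse.

\begin{conjecture}[Erd\H{o}s and Neumann-Lara, see \cite{erdos}]\label{ENL}
For every $k$ there is an integer $f_k$ such that $\chi(G)\ge f_k$ implies $\vec\chi(G)\ge k$.
\end{conjecture}

One may take $f_1=1$ and $f_2=3$. To our knowledge, the existence of $f_k$ had not been decided for any $k\ge3$. The main evidence for the conjecture was its fractional version.

\begin{theorem}[\cite{MW}]\label{MW}
If $\chi_f(G)\ge t\ge1$, then $G$ has an orientation $D$ with $\vec\chi_f(D)\ge t/(4\log_2(2et^2))$.
\end{theorem}

Mohar and Wu also confirmed Conjecture~\ref{ENL} for Kneser graphs, the standard examples with small fractional and large ordinary chromatic number.

\paragraph{Circular Colourings and Circular Homomorphisms}
For $p\ge 2d$, let $C(p,d)$ be the graph on $\Z_p$ whose edges are the pairs $xy$ with $\dist_p(x,y)\ge d$. Homomorphisms to $C(p,d)$ are called \emph{$(p,d)$-colourings}, and a graph which has one has \emph{circular chromatic number} at most $p/d$ (\cite{vince}). We have $\chi(C(p,d))=\lceil p/d\rceil$ and $\chi_f(C(p,d))=p/d$. We denote by $W(p,d)$ the graph obtained from $C(p,d)$ by adding a vertex $*$ adjacent to all others.

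Our result can be phrased using the idea of \cite{HSS} to compare digraphs by maps which are only required to pull back acyclic sets.

\begin{definition}[\cite{HSS}]
A map $\phi:V(D_1)\to V(D_2)$ is a \emph{circular homomorphism} if the pre-image of each acyclic set of $D_2$ is acyclic in $D_1$.
\end{definition}

\begin{proposition}[\cite{HSS}]\label{HSS}
\noindent
\begin{itemize}
\item[(i)] If $D_1$ has a circular homomorphism to $D_2$, then $\vec\chi(D_1)\le\vec\chi(D_2)$ and $\vec\chi_f(D_1)\le\vec\chi_f(D_2)$.
\item[(ii)] The circular homomorphisms from $S(G)$ to $S(H)$ are the graph homomorphisms from $G$ to $H$.
\end{itemize}
\end{proposition}

To refute Conjecture~\ref{ENL}, it is therefore enough to find graphs of unbounded chromatic number whose orientations all map circularly to a single digraph. We use the targets $S(W(p,d))$, which in turn map to $S(K_4)$ when $p/d\le3$.

\paragraph{Juntas}
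Let $T$ be a symmetric, irreducible and aperiodic Markov chain on a finite set $V$. We let $T$ act on $V^N$ by moving all coordinates independently, and we write $Tg(x)$ for the expected value of a function $g$ after one step from $x$. Expectations and inner products on $V^N$ refer to the uniform distribution. We need the following variant of a theorem of \cite{DFR}.

\begin{theorem}[\cite{FR}, Theorem 2.1]\label{FR}
Given $T$ and $0<\varepsilon\le\frac12$, there are $\delta>0$ and $J\in\mathbb N$ such that the following holds for all $N$. If $g_1,g_2:V^N\to[0,1]$ satisfy $\langle g_1,Tg_2\rangle\le\delta$, then there are sets $U_1,U_2\subseteq V^N$, depending on at most $J$ coordinates, with
\[
\E[g_i\one_{V^N\setminus U_i}]\le\varepsilon\quad(i=1,2)\qquad\text{and}\qquad\langle \one_{U_1},T\one_{U_2}\rangle\le\varepsilon .
\]
\end{theorem}

\section{Outline}

Our main result shows that Conjecture~\ref{ENL} fails for every $k\ge5$.

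\begin{theorem}\label{main}
For every $K\in\mathbb N$ and $0<\varepsilon\le1$, there are integers $p,d$ with $2<p/d\le2+\varepsilon$ and a triangle-free graph $G$ with the following properties.
\begin{itemize}
\item $\chi(G)>K$.
\item Every orientation $D$ of $G$ has an acyclic set $X$ such that $G-X$ is $(p,d)$-colourable.
\item Every orientation $D$ of $G$ has a circular homomorphism to $S(W(p,d))$. Hence $\vec\chi(D)\le4$ and $\vec\chi_f(D)\le3+\varepsilon$.
\end{itemize}
\end{theorem}

The graph is built in layers. At each stage it carries a list of maps to $\Z_p\cup\{*\}$, indexed by \emph{labels}, and for every orientation one of these maps is a circular homomorphism. A new vertex comes with a function prescribing its colour under each old label. It may be joined to old vertices as long as no label produces a conflict, and the colour $*$ never counts as a conflict.

The difficulty is to keep the chromatic number large, although each label $3$-colours all vertices which it does not send to $*$. In particular, any bounded number of labels must send a substantial common part of the graph to $*$. Section~\ref{games} provides the two tools which achieve this, and Section~\ref{construction} contains the construction. In Section~\ref{chromatic} we show that a $K$-colouring would be governed by boundedly many labels in each layer. Passing repeatedly to the part of the graph which these labels send to $*$, we arrive at a contradiction to the Borsuk--Ulam theorem.

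Several ideas are borrowed. From \cite{HSS} we take the definition of circular homomorphisms and Proposition~\ref{HSS}; Lemma~\ref{block} resembles their method of controlling all directed cycles by attaching gadgets to an acyclically ordered skeleton. Our layers resemble those of \cite{zykov}. Lemma~\ref{hats} is the hat guessing strategy of \cite{BHKL}. The use of circle-valued functions summed over a chain of label sets with varying amplitudes, combined with a junta theorem, is modelled on the hardness reduction of \cite{openai}. No result of that paper is needed here.

\section{Hat Guessing and Random Orders}\label{games}

We start with the fact that the hat guessing game on a suitable complete bipartite graph can be won for any number of colours. We include the short proof.

\begin{lemma}[\cite{BHKL}]\label{hats}
For finite non-empty sets $U,V$ there are finite sets $I,I'$ and maps $g:V^{I'}\to U^I$ and $g':U^I\to V^{I'}$ with the following property. For all $x\in U^I$ and $x'\in V^{I'}$, we have $g(x')_e=x_e$ for some $e\in I$ or $g'(x)_e=x'_e$ for some $e\in I'$.
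\end{lemma}
\begin{proof}
Let $I:=[|V|]$, let $I'$ be the set of all maps $\varphi:U^I\to V$, and put $g'(x)_\varphi:=\varphi(x)$. Given $x'$, let $x^1,\ldots,x^k$ be all vectors $x$ with $\varphi(x)\ne x'_\varphi$ for every $\varphi$. Then $k<|V|$, as otherwise some $\varphi$ would map these vectors onto $V$, and one of them to $x'_\varphi$. It now suffices to choose $g(x')$ with $g(x')_e=x^e_e$ for $e=1,\ldots,k$.
\end{proof}

Let $Q$ and $A$ be finite non-empty sets of \emph{questions} and \emph{answers}, and let $r\ge1$. A \emph{move} is an element of $Q\times A$, and a \emph{play} is a sequence of $r$ moves. A \emph{strategy} $\Phi$ assigns an answer to every non-empty sequence of at most $r$ questions. The play $(q_1,a_1),\ldots,(q_r,a_r)$ \emph{follows} $\Phi$ if $a_i=\Phi(q_1,\ldots,q_i)$ for all $i$.

The next lemma says that a player without memory can follow a given strategy on at least one board, if the game is played on sufficiently many boards at once.

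\begin{lemma}\label{boards}
For every strategy $\Phi$ there are a finite set $E$ and a map $F:Q^E\to A^E$ with the following property. For every $Y\subseteq Q^E$ with $|Y|\le r$, there are $e\in E$ and a play following $\Phi$ which contains all moves $(y_e,F(y)_e)$ with $y\in Y$.
\end{lemma}
\begin{proof}
Call a partial order $P$ on $[r]$ \emph{solvable} if there are a finite set $E$, linear orders $<_e$ on $[r]$ for $e\in E$, and guessing rules for $r$ players, such that the following holds for all $y^1,\ldots,y^r\in Q^E$. Player $i$ sees the vectors $y^k$ with $k\le_P i$, and guesses $y^k_e$ for all $e\in E$ and $k<_ei$. For some $e$, all guesses of all players at $e$ are correct.

We show that every $P$ is solvable, by induction on the number of incomparable pairs. A linear order is solvable with $|E|=1$. Otherwise, let $a,b$ be incomparable. Let $P_1$ and $P_2$ be the partial orders generated by $P$ together with $a<b$ and $b<a$, respectively. They are solvable, say with sets $E_1$ and $E_2$. Let $U$ be the set of families $(y^k)_{k\le_Pa}$ of vectors in $Q^{E_1}$, and let $V$ be the set of families $(y^k)_{k\le_Pb}$ of vectors in $Q^{E_2}$. Apply Lemma~\ref{hats}, and let $E$ be the disjoint union of $I\times E_1$ and $I'\times E_2$, with the inherited orders $<_e$.

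Given $y^1,\ldots,y^r\in Q^E$, let $x\in U^I$ record the vectors $y^k$ with $k\le_Pa$ on the copies of $E_1$. Let $x'\in V^{I'}$ record those with $k\le_Pb$ on the copies of $E_2$. On the copy $\{e\}\times E_1$, the players use their rules for $P_1$. Only players $i\ge_Pb$ lack information for this, and what they lack is part of $x_e$. These players see $x'$, and they take the missing data from $g(x')_e$. Symmetrically, on $\{e\}\times E_2$ the rules for $P_2$ are used, with missing data taken from $g'(x)_e$. On at least one copy the substituted data are correct, and so $P$ is solvable.

Now let $P$ be the antichain, with corresponding set $E_0$. Define $F_i:Q^{E_0}\to A^{E_0}$ as follows: $F_i(y^i)_e$ is the value of $\Phi$ on the guesses of player $i$ at $e$, listed according to $<_e$ and followed by $y^i_e$. Then for all $y^1,\ldots,y^r$ there is an $e\in E_0$ at which the moves $(y^i_e,F_i(y^i)_e)$, listed according to $<_e$, form a play following $\Phi$.

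It remains to replace $F_1,\ldots,F_r$ by a single map. Define sets $\emptyset=N_0\subseteq N_1\subseteq\ldots\subseteq N_r=:E$, where $N_k$ arises from $N_{k-1}$ by adding a new copy $E_\varphi$ of $E_0$ for every map $\varphi:Q^{N_{k-1}}\to[r]$. On $E_\varphi$, let $F(y)$ equal $F_i(y|_{E_\varphi})$ with $i=\varphi(y|_{N_{k-1}})$.

Let $1\le|Y|\le r$. The number of different restrictions of members of $Y$ to $N_k$ lies in $[r]$ and is non-decreasing in $k$. It is therefore the same for $k-1$ and $k$, for some $k\in[r]$. Choose $\varphi$ to be injective on the restrictions to $N_{k-1}$. Two members of $Y$ with the same value of $\varphi$ then agree on $N_{k-1}$, hence on $N_k$, and in particular on $E_\varphi$. So on $E_\varphi$ each $F_i$ is applied to at most one vector. Choosing arbitrary vectors for the unused indices $i$, we find the required $e$ in $E_\varphi$.
\end{proof}

Our second tool concerns the following random process on $[M]$. By a \emph{tuple} we mean a sequence of $s$ distinct elements of $[M]$. In each of $R$ rounds, an adversary who knows the past divides the entries of every tuple into \emph{left} and \emph{right} entries. Then a uniformly random linear order of $[M]$ is drawn. A tuple \emph{survives} the round if its left entries precede its right entries. After the last round, the adversary partitions $[M]$ into at most $C$ classes, and finally $m\in[M]$ is drawn uniformly.

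\begin{lemma}\label{orders}
For all $s,R,C\ge1$ and $\gamma>0$ there is an $M$ such that, against every adversary, with probability at least $1-\gamma$ the class of $m$ contains a tuple which survives all rounds.
\end{lemma}
\begin{proof}
Call a family of tuples \emph{$\alpha$-dense} if every set of at least $\alpha M$ elements contains one of them. Given $\alpha>0$, choose an integer $k$ with $\exp(-k\alpha/(s2^{s+1}))\le\frac14$, and put $\alpha':=\alpha2^{-k-1}$. We claim that the members of an $\alpha'$-dense family which survive one round form an $\alpha$-dense family with probability at least $1-2^{-M}$.

Generate the order by giving the elements independent uniform numbers from $[0,1]$, and reveal the binary digits one position at a time. Fix a set $L\subseteq[M]$ with $|L|\ge\alpha M$. The first $i<k$ digits divide $L$ into at most $2^i$ cells. In each cell, pick disjoint members of the family until fewer than $\alpha'M$ elements remain. This yields at least $\alpha M/(2s)$ disjoint tuples. Such a tuple survives if the next digit is $0$ on its left entries and $1$ on its right entries. These events are independent and have probability $2^{-s}$ each. Hence the probability that no member of the family inside $L$ survives is at most
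\[
(1-2^{-s})^{k\alpha M/(2s)}\le4^{-M}.
\]
A union bound over $L$ proves the claim.

Put $\alpha_R:=\gamma/(2C)$ and $\alpha_{i-1}:=\alpha_i'$. Choose $M\ge s/\alpha_0$ with $R2^{-M}\le\gamma/2$. The family of all tuples is $\alpha_0$-dense, so with probability at least $1-\gamma/2$ the final survivors are $\alpha_R$-dense. The classes of size less than $\alpha_RM$ contain at most $\gamma M/2$ elements in total, and the lemma follows.
\end{proof}

\section{The Construction and its Circular Homomorphisms}\label{construction}

In this section we fix positive integers $K,n,\ell,s_0$, a real number $\eta>0$ and an even integer $p>6n+4$. Their values will be chosen in Section~\ref{chromatic}. We put
\[
d:=\frac p2-3n-2\qquad\text{and}\qquad s:=3^ns_0 .
\]

\begin{definition}
A \emph{system} $\Sy$ consists of a graph $G$, a finite non-empty set $\Lambda$ of \emph{labels}, and maps $c_\lambda:V(G)\to\Z_p\cup\{*\}$ for $\lambda\in\Lambda$, such that $c_\lambda$ is a $(p,d)$-colouring of $G-X_\lambda$, where $X_\lambda:=c_\lambda^{-1}(*)$. It is \emph{$q$-complete} if for any $q$ orientations of $G$ there is a label $\lambda$ such that $X_\lambda$ is acyclic in each of them.
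\end{definition}

The acyclic sets of $S(W(p,d))$ are $\{*\}$ and the independent sets of $C(p,d)$. This gives the following.

\begin{observation}\label{circ}
Let $D$ be an orientation of $G$. Then $c_\lambda$ is a circular homomorphism from $D$ to $S(W(p,d))$ if and only if $X_\lambda$ is acyclic in $D$.
\end{observation}

\paragraph{Blocks}
A \emph{request} of a system $\Sy$ is a sequence $\rho=(f;u_1,\ldots,u_k)$ with $0\le k\le s$, where $f:\Lambda\to\Z_p$ and $u_1,\ldots,u_k$ are vertices of $G$, not necessarily distinct, such that
\[
c_\lambda(u_a)=*\quad\text{or}\quad\dist_p(c_\lambda(u_a),f(\lambda))\ge d\qquad\text{for all }\lambda\in\Lambda,\ a\in[k].
\]
For $M\ge s$, the \emph{block} $B=B(\Sy,M)$ is the following graph. Take $M$ disjoint copies of $G$, with vertex sets $V(G)\times\{m\}$ for $m\in[M]$. For every request $\rho=(f;u_1,\ldots,u_k)$ and every tuple $\m=(m_1,\ldots,m_s)$, add a vertex $(\rho,\m)$ adjacent to $(u_1,m_1),\ldots,(u_k,m_k)$. The neighbours of a new vertex lie in different copies, so $B$ is triangle-free if $G$ is.

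Given $q\ge1$, a \emph{question} for $B$ consists of a label $\sigma\in\Lambda$ and orientations $D_1,\ldots,D_q$ of $B$. An \emph{answer} consists of linear orders $<_1,\ldots,<_q$ of $[M]$. The resulting move \emph{marks} $(\rho,\m)$ if for every $i\in[q]$, the entries $m_a$ for which $(u_a,m_a)$ is an in-neighbour of $(\rho,\m)$ in $D_i$ precede all other entries of $\m$ in $<_i$. The move defines a map $c:V(B)\to\Z_p\cup\{*\}$ by
\begin{equation}\label{blockcol}
c(u,m):=c_\sigma(u),\qquad
c(\rho,\m):=\begin{cases}*&\text{if $(\rho,\m)$ is marked,}\\ f(\sigma)&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{block}
The map $c$ is a $(p,d)$-colouring of $B-c^{-1}(*)$. If $X_\sigma\times\{m\}$ is acyclic in $D_i$ for all $m\in[M]$, then $c^{-1}(*)$ is acyclic in $D_i$.
\end{lemma}
\begin{proof}
The first statement holds by the definition of a request. For the second, note that the new vertices are pairwise non-adjacent. A directed cycle in $c^{-1}(*)$ cannot stay inside one copy of $G$, and it can leave a copy only through a marked vertex. Each time it does so, it enters a copy which comes strictly later in $<_i$. This is impossible.
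\end{proof}

Lemma~\ref{block} holds for every answer. We shall use this freedom to keep the chromatic number large.

\paragraph{Towers and Descents}
A \emph{tower} of height $j$ is a sequence of systems $\Sy_0,\ldots,\Sy_j$, with graphs $G_i$ and label sets $\Lambda_i$, where $G_0$ has no vertices and $|\Lambda_0|=1$. In our towers, $G_i$ will be a disjoint union of blocks over $\Sy_{i-1}$. The next definition describes the choice of one copy of $G_{i-1}$ in one block, together with some new vertices of that block.

\begin{definition}
A \emph{step} at level $i\in[j]$ consists of a set $Z_i\subseteq\Lambda_i$, maps $\pi_i:\Lambda_i\to\Lambda_{i-1}$ and $\iota_i:V(G_{i-1})\to V(G_i)$, and a partial map $R_i$ from the requests of $\Sy_{i-1}$ to $V(G_i)$, such that for all $\lambda\in\Lambda_i$:
\begin{enumerate}
\item[(S1)] $c_\lambda(\iota_i(u))=c_{\pi_i(\lambda)}(u)$ for all $u\in V(G_{i-1})$.
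\item[(S2)] If $v=R_i(f;u_1,\ldots,u_k)$ is defined, then $c_\lambda(v)\in\{f(\pi_i(\lambda)),*\}$, and $c_\lambda(v)=*$ if $\lambda\in Z_i$.
\end{enumerate}
A \emph{descent} is a sequence of steps at the levels $j,j-1,\ldots,1$ with $\pi_i(Z_i)\subseteq Z_{i-1}$ for all $i$, where $Z_0:=\Lambda_0$.
\end{definition}

Given a descent, we use the maps $\iota$ to regard the vertices of $G_k$ as vertices of $G_i$ for all $i\ge k$. For $\lambda\in\Lambda_i$ and $k\le i$, we write $\lambda|k$ for the image of $\lambda$ in $\Lambda_k$ under the maps $\pi$, and we put
\[
h(\lambda):=\max\{k\le i:\lambda|k\in Z_k\}.
\]
Then $\lambda|k\in Z_k$ if and only if $k\le h(\lambda)$, and $h(\lambda|k)=\min\{h(\lambda),k\}$.

A descent \emph{respects} a $K$-colouring $\kappa$ of $G_j$ if
\[
\kappa(R_i(f;u_1,\ldots,u_k))\notin\{\kappa(u_1),\ldots,\kappa(u_k)\}
\]
whenever the left-hand side is defined. A \emph{demand} of size $r$ assigns to every $i\in[j]$ and every sequence of steps at the levels $j,\ldots,i+1$ a set of at most $r$ labels from $\Lambda_i$. A descent \emph{meets} the demand if, for every $i$, the set assigned to its steps above level $i$ is contained in $Z_i$.

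\paragraph{Random Requests}
We cannot arrange that the maps $R_i$ are defined everywhere. We therefore specify the requests which will be needed.

A \emph{profile} is a vector $t\in\{0,\ldots,p\}^\ell$ with at most $n$ non-zero entries, at least one of which equals $p$. We put
\[
\lo(t):=\min\supp t,\qquad\hi(t):=\max\supp t+|\{i:t_i\text{ is odd}\}| .
\]
For integer vectors we write $w\prec t$ if $w\ne t$ and $w$ arises from $t$ by changing some odd entries by $\pm1$. If $t$ is a profile, there are at most $3^n$ such vectors $w$. Since $p$ is even, they are profiles as well, and
\[
\lo(t)\le\lo(w)\le\hi(w)<\hi(t).
\]

Fix a descent and a profile $t$ with $\hi(t)\le j$. Let $\Omega_t$ be the set of all assignments $\xi$ of values from $\Z_p$ to the variables $z_i$ and $\theta_i(\lambda)$, where $\lo(t)\le i\le\hi(t)$ and $\lambda\in\Lambda_i$. Each $\xi\in\Omega_t$ defines a function $f_{t,\xi}:\Lambda_{\hi(t)}\to\Z_p$ by
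\begin{equation}\label{function}
f_{t,\xi}(\lambda):=z_{\max\{h(\lambda),\lo(t)\}}+\sum_{i\in\supp t}\min\{\theta_i(\lambda|i),t_i\}.
\end{equation}
Here the minima are taken in the integers, and the sum is taken modulo $p$.

For $w\prec t$ we define a map $\Psi_{t,w}:\Omega_t\to\Omega_w$. Let $i_0$ be the least index with $t_{i_0}=p$, and note that $w_{i_0}=p$. First add
\begin{equation}\label{correction}
z_{\max\{h(\lambda),\lo(t)\}}-z_{\max\{h(\lambda),\lo(w)\}}
\end{equation}
to $\theta_{i_0}(\lambda)$, for every $\lambda\in\Lambda_{i_0}$. Then add $p/2$ to every $z_i$, and finally discard the variables which do not belong to $\Omega_w$. The first two operations are bijections, so $\Psi_{t,w}$ takes the uniform distribution to the uniform distribution.

The term \eqref{correction} vanishes if $h(\lambda)\ge\lo(w)$. Let $\mu\in\Lambda_{\hi(w)}$. If $h(\mu)\ge\lo(w)$, then also $h(\mu|i_0)\ge\lo(w)$, and otherwise $h(\mu|i_0)=h(\mu)$. In both cases we obtain, in terms of the values given by $\xi$,
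\begin{equation}\label{flip}
f_{w,\Psi_{t,w}(\xi)}(\mu)=\frac p2+z_{\max\{h(\mu),\lo(t)\}}+\sum_{i\in\supp w}\min\{\theta_i(\mu|i),w_i\}.
\end{equation}

From now on, $T$ denotes the random walk on the path $0,1,\ldots,p-1$ which moves to each neighbour with probability $\frac14$ and otherwise stays where it is. It acts on $\Omega_t$ by moving all variables independently. One step of $T$ changes each value of $f_{t,\xi}$ by at most $n+1$.

We now define a random request $\rho_t(\xi)$ and a random vertex $v_t(\xi)$, by recursion on $\hi(t)$. For every $w\prec t$, carry out the following trial $s_0$ times, all trials being independent. Starting from $\xi$, apply one step of $T$, then $\Psi_{t,w}$, and then another step of $T$. This gives some $\xi'\in\Omega_w$. Generate $v_w(\xi')$ with fresh randomness; it may be undefined. Let $u_1,\ldots,u_k$ be the vertices obtained in all these trials, regarded as vertices of $G_{\hi(t)}$. Then $k\le s$, and we put
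\[
\rho_t(\xi):=(f_{t,\xi};u_1,\ldots,u_k)\qquad\text{and, if }\hi(t)<j,\qquad v_t(\xi):=R_{\hi(t)+1}(\rho_t(\xi)).
\]

\begin{lemma}\label{request}
The sequence $\rho_t(\xi)$ is always a request of $\Sy_{\hi(t)}$. Its distribution depends on the descent only through the steps at the levels $\lo(t)+1,\ldots,\hi(t)$.
\end{lemma}
\begin{proof}
Let $u=v_w(\xi')$ come from one of the trials, and let $\lambda\in\Lambda_{\hi(t)}$ satisfy $c_\lambda(u)\ne*$. Put $\mu:=\lambda|\hi(w)$. By (S1) and (S2), we have $c_\lambda(u)=f_{w,\xi'}(\mu)$ and $h(\lambda)\le\hi(w)$. Hence $h(\mu)=h(\lambda)$.

Let $\xi_1$ be the assignment after the first step of $T$ in this trial. By \eqref{function} and \eqref{flip}, the value $f_{w,\Psi_{t,w}(\xi_1)}(\mu)$ is within distance $n$ of $f_{t,\xi_1}(\lambda)+p/2$. Accounting for the two steps of $T$, we get
\[
\dist_p(c_\lambda(u),f_{t,\xi}(\lambda))\ge\frac p2-n-2(n+1)=d.
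\]

For the second statement, note that $\max\{h(\lambda),\lo(t)\}$ and the labels $\lambda|i$ with $i\ge\lo(t)$ are determined by the indicated steps. So the same is true of $f_{t,\xi}$ and $\Psi_{t,w}$. By induction, $v_w$ depends only on the levels $\lo(w)+1,\ldots,\hi(w)+1$. These are among the indicated levels, as are those of the maps $\iota$ which carry $v_w$ to $G_{\hi(t)}$.
\end{proof}

We call a descent \emph{reliable} if for every profile $t$ with $\hi(t)<j$, and for uniformly random $\xi\in\Omega_t$, the vertex $v_t(\xi)$ is undefined with probability at most $\eta$. The following is the main result of this section.

\begin{theorem}\label{tower}
For all $j\ge0$ and $q,r\ge1$ there is a tower of height $j$ with the following properties.
\begin{enumerate}
\item[(i)] The graph $G_j$ is triangle-free, and $\Sy_j$ is $q$-complete.
\item[(ii)] For every set of at most $r$ $K$-colourings of $G_j$ and every demand of size $r$, there is a reliable descent which respects these colourings and meets the demand.
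\end{enumerate}
\end{theorem}
\begin{proof}
We use induction on $j$, for all $q$ and $r$ simultaneously. The case $j=0$ is trivial. For $j\ge1$, let $M$ be given by Lemma~\ref{orders} for
\[
s,\qquad R=qr,\qquad C=K^{rs},\qquad\gamma=\eta/(p+1)^\ell .
\]
Put $N:=(M!)^{qr}$. Note that $M$ and $N$ have been fixed before any graph is chosen. Let $\Sy_0,\ldots,\Sy_{j-1}$ be a tower for the parameters $q':=qM$ and $r':=2rMN$, which we call the \emph{lower tower}. Let $B:=B(\Sy_{j-1},M)$, and let $Q$ and $A$ be its sets of questions and answers. There are exactly $N$ sequences of $r$ answers.

Consider a play, a set $\mathcal K$ of $K$-colourings of $B$ and an index $m\in[M]$. We say that a request $\rho=(f;u_1,\ldots,u_k)$ is \emph{served} by the vertex $(\rho,\m)$ if this vertex is marked by every move of the play and
\begin{equation}\label{served}
\kappa(u_a,m_a)=\kappa(u_a,m)\qquad\text{for all }\kappa\in\mathcal K,\ a\in[k].
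\end{equation}
We call a play \emph{good} if for every $\mathcal K$ with $|\mathcal K|\le r$ and all demands $\Delta^1,\ldots,\Delta^M$ of size $r$ for the lower tower, there are an index $m\in[M]$ and a reliable descent of the lower tower such that:
\begin{enumerate}
\item[(a)] The descent respects the colourings $\kappa(\cdot,m)$ with $\kappa\in\mathcal K$, and it meets $\Delta^m$.
\item[(b)] The labels occurring in the questions of the play belong to $Z_{j-1}$.
\item[(c)] For every profile $t$ with $\hi(t)=j-1$ and uniformly random $\xi\in\Omega_t$, the request $\rho_t(\xi)$ is served by some vertex with probability at least $1-\eta$.
\end{enumerate}

\emph{We claim that there is a strategy $\Phi$ such that every play following $\Phi$ is good.} Suppose not. The game is finite and has perfect information. So there is a rule for asking each question, depending on the previous answers, under which no resulting play is good. For every $\omega\in A^r$, choose $\mathcal K_\omega$ and $\Delta^1_\omega,\ldots,\Delta^M_\omega$ witnessing that the play with the answers $\omega$ is not good.

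We treat all $\omega$ and $m$ at once. There are at most $rMN$ colourings $\kappa(\cdot,m)$ with $\omega\in A^r$, $\kappa\in\mathcal K_\omega$ and $m\in[M]$. Form the union of all demands $\Delta_\omega^m$. If $j\ge2$, add to it at level $j-1$ the labels occurring in the $N$ plays. This demand has size at most $r'$. By induction there is a single reliable descent of the lower tower which satisfies (a) and (b) for every pair $(\omega,m)$. Fix this descent. The distributions of the requests $\rho_t(\xi)$ are now independent of $(\omega,m)$.

Choose $\omega$ and $m$ uniformly and independently, and consider a fixed request $\rho=(f;u_1,\ldots,u_k)$. Each of the $qr$ orientations in the play divides the entries of every tuple $\m$ into left entries, those belonging to in-neighbours of $(\rho,\m)$, and right entries. It is chosen before the corresponding order is drawn. At the end, partition the indices $m'\in[M]$ according to the values $\kappa(u_a,m')$ for $\kappa\in\mathcal K_\omega$ and $a\in[k]$. This gives at most $K^{rs}$ classes. If a tuple $\m$ inside the class of $m$ survives all rounds, then $(\rho,\m)$ serves $\rho$. By Lemma~\ref{orders}, the request $\rho$ is served with probability at least $1-\gamma$.

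Average this bound over $\rho=\rho_t(\xi)$, and sum over the at most $(p+1)^\ell$ profiles in (c). We find a pair $(\omega,m)$ for which the failure probabilities in (c) add up to at most $\eta$. This pair satisfies (a), (b) and (c), contrary to the choice of the witnesses for $\omega$. The claim is proved.

We now define $\Sy_j$. Let $E$ and $F$ be given by Lemma~\ref{boards} for $\Phi$. Let $G_j$ be the disjoint union of copies $B_e$ of $B$, for $e\in E$, and let $\Lambda_j:=Q^E$. For $y\in\Lambda_j$, let $c_y$ be given on $B_e$ by \eqref{blockcol} for the move $(y_e,F(y)_e)$. By Lemma~\ref{block} this is a system.

\begin{enumerate}
\item[(i)] The graph $G_j$ is triangle-free because $B$ is. Let $q$ orientations of $G_j$ be given. On the copies of $G_{j-1}$ in $B_e$ they induce $qM$ orientations of $G_{j-1}$, and there is a label $\sigma_e\in\Lambda_{j-1}$ such that $X_{\sigma_e}$ is acyclic in all of these. Let $y_e$ consist of $\sigma_e$ and the $q$ given orientations of $B_e$. By Lemma~\ref{block}, the set $X_y$ is acyclic in all $q$ orientations.

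\item[(ii)] Let at most $r$ colourings and a demand $\Delta$ of size $r$ be given. Let $Z_j$ be the set demanded at level $j$. By Lemma~\ref{boards} there are $e\in E$ and a good play containing the moves $(y_e,F(y)_e)$ for all $y\in Z_j$. Let $\mathcal K$ consist of the restrictions of the given colourings to $B_e$.

Every $m\in[M]$ now defines a step at level $j$. Let $\pi_j(y)$ be the label in the question $y_e$, and let $\iota_j(u)$ be the vertex $(u,m)$ of $B_e$. Let $R_j(\rho)$ be a vertex of $B_e$ serving $\rho$, if there is one. Conditions (S1) and (S2) follow from \eqref{blockcol}, since a serving vertex is marked by all moves of the play. Let $\Delta^m$ be the demand for the lower tower obtained from $\Delta$ by fixing this step at level $j$.

As the play is good, we obtain an index $m$ and a reliable descent of the lower tower satisfying (a), (b) and (c). Extend it by the step belonging to $m$. The result is a descent by (b), it is reliable by (c), and it meets $\Delta$ by (a). It respects the colourings below level $j$ by (a). It also does so at level $j$, by \eqref{served} and because $(\rho,\m)$ is adjacent to every $(u_a,m_a)$.\qedhere
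\end{enumerate}
\end{proof}

\section{The Chromatic Number of the Construction}\label{chromatic}

We prepare the proof of Theorem~\ref{main} with three lemmas. The first one attaches a junta to a single function.

\begin{lemma}\label{junta}
For all $p\ge2$ and $0<\eta\le1$ there are $\delta>0$ and $J\in\mathbb N$ such that the following holds for all $N$. For every $g:\Z_p^N\to[0,1]$ there is a set $U\subseteq\Z_p^N$, depending on at most $J$ coordinates, with
\[
\E[g\one_{\Z_p^N\setminus U}]\le\eta\qquad\text{and}\qquad\Pr[\xi\in U\text{ and }Tg(\xi)<\delta]\le\eta .
\]
\end{lemma}
\begin{proof}
Take $\delta$ and $J$ from Theorem~\ref{FR} for $\varepsilon=\eta^2/4$, and let $Y:=\{\xi:Tg(\xi)<\delta\}$. Then $\langle g,T\one_Y\rangle=\langle Tg,\one_Y\rangle\le\delta$. Let $U:=U_1$ and $U_2$ be the sets obtained for $g_1=g$ and $g_2=\one_Y$. The first inequality is immediate.

The transition matrix of the walk on the path is symmetric and diagonally dominant. Hence it is positive semidefinite, and so are its tensor powers. Since $T$ fixes the constant functions, it follows that
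\[
\Pr[U_1\cap U_2]^2\le\langle\one_{U_1\cap U_2},T\one_{U_1\cap U_2}\rangle\le\langle\one_{U_1},T\one_{U_2}\rangle\le\eta^2/4 .
\]
Therefore $\Pr[U\cap Y]\le\Pr[U_1\cap U_2]+\Pr[Y\setminus U_2]\le\eta$.
\end{proof}

\begin{lemma}\label{intervals}
For all $n,L\ge1$ there is an $\ell$ with the following property. Suppose that every non-empty $I\subseteq[\ell]$ with $|I|\le n$ is assigned a set $H(I)$ of at most $L$ integers from $[\min I,\max I+n]$. Then there are $i_1<\ldots<i_n$ in $[\ell]$ and disjoint intervals $P_1,\ldots,P_n\subseteq[\ell]$ such that
\[
H(\{i_a:a\in A\})\subseteq\bigcup_{a\in A}P_a\qquad\text{for all non-empty }A\subseteq[n].
\]
\end{lemma}
\begin{proof}
Consider the sequences $x_1<i_1<y_1<\ldots<x_n<i_n<y_n$ of multiples of $n$ in $[\ell]$, and suppose that the assertion fails for each of them with $P_a:=[x_a,y_a]$. Note that $y_a\ge i_a+n$. So for each sequence there are a set $A$ and consecutive elements $a<a'$ of $A$ such that $H(\{i_b:b\in A\})$ has an element strictly between $y_a$ and $x_{a'}$. Colour the sequence by $(A,a)$. If $\ell$ is large, Ramsey's theorem gives a set of $3n(L+1)$ multiples of $n$ in which all sequences have the same colour $(A,a)$.

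Use the smallest elements of this set for the terms up to $i_a$, and the largest ones for the terms from $i_{a'}$ on. This fixes $I:=\{i_b:b\in A\}$. Among the remaining elements, the terms $y_a,\ldots,x_{a'}$ can be placed in $L+1$ ways such that the intervals $[y_a,x_{a'}]$ are pairwise disjoint. Each of these intervals meets $H(I)$, which contradicts $|H(I)|\le L$.
\end{proof}

The third lemma is a standard application of the Borsuk--Ulam theorem, in the manner of Tucker's lemma (cf.\ \cite{matousek}). Let
\[
\Sigma:=\{x\in\Z^n:\max\nolimits_a|x_a|=p\}.
\]

\begin{lemma}\label{sphere}
Let $p\ge2$ be even and $n>2K$. For every map $c:\Sigma\to[K]$ there are $x,y\in\Sigma$ with $y\prec x$ and $c(x)=c(-y)$.
\end{lemma}
\begin{proof}
Subdivide the boundary of $[-p,p]^n$ into cubes of side length $2$. The points of $\Sigma$ are the centres of the faces of this complex, and $\prec$ is proper inclusion of faces. So the chains of $\prec$ form an antipodally symmetric triangulation of an $(n-1)$-sphere.

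Put $c'(x):=2c(x)$ if the first non-zero entry of $x$ is positive, and $c'(x):=2c(x)-1$ otherwise. Then $c'(x)\ne c'(-x)$. Send $x$ to the unit vector $e_{c'(x)}\in\mathbb R^{2K}$ if $c'(x)>c'(-x)$, and to $-e_{c'(-x)}$ otherwise. Extending affinely over the simplices gives an odd continuous map. Since $2K\le n-1$, this map has a zero by the Borsuk--Ulam theorem. Hence two comparable points $x,y$ are sent to $e_\alpha$ and $-e_\alpha$ for some $\alpha$. This means $c'(x)=\alpha=c'(-y)$, and so $c(x)=c(-y)$. If $y\prec x$ we are done. Otherwise $-x\prec-y$, and the pair $(-y,-x)$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We choose the constants in the following order. Let $n:=2K+1$. Let $p>6n+4$ be even and so large that $d=p/2-3n-2$ satisfies $p/d\le2+\varepsilon$. Put $\eta:=1/(6K|\Sigma|^2)$, and take $\delta$ and $J$ from Lemma~\ref{junta}. Take $\ell$ from Lemma~\ref{intervals} for $L=KJp^n$, and let $s_0:=\lceil1/(\eta\delta^2)\rceil$. Finally, apply Theorem~\ref{tower} with
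\[
j=\ell+n,\qquad q=1,\qquad r=KJ(p+1)^\ell,
\]
and let $G:=G_j$. Every profile $t$ satisfies $\hi(t)<j$.

The graph $G$ is triangle-free, and $\Sy_j$ is $1$-complete. Together with Observation~\ref{circ} and Proposition~\ref{HSS}, this proves the statements on orientations, since $\chi(W(p,d))=4$ and $\chi_f(W(p,d))=1+p/d$. It remains to show that $\chi(G)>K$. Suppose that $\kappa$ is a $K$-colouring of $G$.

\emph{Choice of the descent.} Given a descent, a profile $t$ and a colour $\alpha\in[K]$, define $g_{t,\alpha}:\Omega_t\to[0,1]$ by
\[
g_{t,\alpha}(\xi):=\Pr[v_t(\xi)\text{ is defined and }\kappa(v_t(\xi))=\alpha].
\]
Lemma~\ref{junta} gives a set $U_{t,\alpha}\subseteq\Omega_t$ and at most $J$ variables on which it depends. We select these by a fixed rule which looks only at the function $g_{t,\alpha}$. A variable is \emph{relevant for $t$} if it is selected for some $\alpha$. By Lemma~\ref{request}, the function $g_{t,\alpha}$ is determined by the steps above level $\lo(t)$, and hence so are the variables relevant for $t$.

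We may therefore define a demand as follows. At level $i$, it asks for all labels $\lambda|i$ such that some variable $\theta_k(\lambda)$ is relevant for a profile $t$ with $\lo(t)=i$. (To sequences of steps which do not extend to a descent, it assigns the empty set.) This demand has size at most $r$. Fix a reliable descent which meets it and respects $\kappa$. Then
\begin{equation}\label{relevant}
h(\lambda)\ge\lo(t)\qquad\text{whenever $\theta_k(\lambda)$ is relevant for $t$.}
\end{equation}

\emph{Sets of colours.} From now on, $\xi$ is a uniformly random assignment to the variables $z_i$ and $\theta_i(\lambda)$ of all levels $i\in[j]$. We restrict it to $\Omega_t$ when necessary. Let $\overline\xi$ arise from $\xi$ by adding $p/2$ to every $z_i$. Put
\[
\Gamma_t(\xi):=\{\alpha\in[K]:\xi\in U_{t,\alpha}\}.
\]
If $\Gamma_t(\xi)$ is empty, then $v_t(\xi)$ is undefined or has a colour $\alpha$ with $\xi\notin U_{t,\alpha}$. By reliability and Lemma~\ref{junta},
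\begin{equation}\label{nonempty}
\Pr[\Gamma_t(\xi)=\emptyset]\le(K+1)\eta .
\end{equation}
We claim that moreover
\begin{equation}\label{disjoint}
\Pr[\Gamma_t(\xi)\cap\Gamma_w(\overline\xi)\ne\emptyset]\le3K\eta\qquad\text{for all }w\prec t .
\end{equation}

To see this, fix $\alpha$, write $\Psi:=\Psi_{t,w}$, and let $\beta:=T((Tg_{w,\alpha})\circ\Psi)$. Then $\beta(\xi)$ is the probability that one trial for $w$, started at $\xi$, produces a vertex of colour $\alpha$. Since the descent respects $\kappa$, the vertex $v_t(\xi)$ can have colour $\alpha$ only if this happens in none of the $s_0$ trials. Hence $g_{t,\alpha}\le(1-\beta)^{s_0}$. By the symmetry of $T$,
\[
\E\big[Tg_{t,\alpha}(\xi)\cdot Tg_{w,\alpha}(\Psi(\xi))\big]=\E[g_{t,\alpha}\beta]\le\max_{0\le x\le1}x(1-x)^{s_0}\le\frac1{s_0}\le\eta\delta^2 .
\]
So the probability that both factors on the left are at least $\delta$ is at most $\eta$. As $\xi$ and $\Psi(\xi)$ are both uniformly distributed, Lemma~\ref{junta} yields
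\[
\Pr[\xi\in U_{t,\alpha}\text{ and }\Psi(\xi)\in U_{w,\alpha}]\le3\eta .
\]
On $\Omega_w$, the assignments $\Psi(\xi)$ and $\overline\xi$ differ only in variables $\theta_{i_0}(\lambda)$ with $h(\lambda)<\lo(w)$. By \eqref{relevant}, none of these is relevant for $w$. Thus $\Psi(\xi)\in U_{w,\alpha}$ if and only if $\overline\xi\in U_{w,\alpha}$. Summing over $\alpha$ proves \eqref{disjoint}.

\emph{Colouring the sphere.} For non-empty $I\subseteq[\ell]$ with $|I|\le n$, let $H(I)$ be the set of all $k$ such that $z_k$ is relevant for some profile with support $I$. Then $|H(I)|\le KJp^n$ and $H(I)\subseteq[\min I,\max I+n]$. Let $i_1,\ldots,i_n$ and $P_1,\ldots,P_n$ be given by Lemma~\ref{intervals}.

For $x\in\Sigma$, let $t(x)$ be the profile with the entry $|x_a|$ at position $i_a$, for $a\in[n]$, and zeros elsewhere. Let $\xi^x$ arise from $\xi$ by adding $p/2$ to $z_k$ whenever $k\in P_a$ for some $a$ with $x_a<0$. Each $\xi^x$ is uniformly distributed. We put
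\[
\Gamma(x):=\Gamma_{t(x)}(\xi^x).
\]

Let $y\prec x$. Then $t(-y)=t(y)\prec t(x)$. If $y_a\ne0$, then $-y_a$ and $x_a$ have opposite signs, so $\xi^{-y}$ and $\overline{\xi^x}$ agree on all $z_k$ with $k\in P_a$. By the choice of the intervals, this covers all variables $z_k$ relevant for $t(y)$. The two assignments also agree on all variables $\theta_k(\lambda)$. Hence $\Gamma(-y)=\Gamma_{t(y)}(\overline{\xi^x})$, and \eqref{disjoint} gives
\[
\Pr[\Gamma(x)\cap\Gamma(-y)\ne\emptyset]\le3K\eta .
\]

We have $|\Sigma|(K+1)\eta+3K|\Sigma|^2\eta<1$. In view of \eqref{nonempty}, there is therefore a $\xi$ for which all sets $\Gamma(x)$ are non-empty, and $\Gamma(x)\cap\Gamma(-y)=\emptyset$ whenever $y\prec x$. Choosing $c(x)\in\Gamma(x)$ for every $x\in\Sigma$ contradicts Lemma~\ref{sphere}. So $G$ has no $K$-colouring, and the proof is complete.
\end{proof}

\section{Conclusive Remarks}

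Theorem~\ref{main} shows that the fractional chromatic number in Theorem~\ref{MW} cannot be replaced by the chromatic number, however slowly the lower bound is allowed to grow. Conversely, Theorem~\ref{MW} implies that our graphs have bounded fractional chromatic number.

The value $q=1$ played no role in the lower bound on $\chi(G)$. Taking larger $q$ in the proof of Theorem~\ref{main} gives a stronger statement.

\begin{corollary}
For all $K,q\in\mathbb N$ there is a triangle-free graph $G$ with $\chi(G)>K$ such that, for any $q$ orientations of $G$, the set $V(G)$ can be partitioned into three independent sets and one set which is acyclic in all $q$ orientations.
\end{corollary}

The \emph{cochromatic number} of a graph is the least number of cliques and independent sets covering its vertices. \cite{EG} asked whether a graph of large cochromatic number must contain a subgraph of large dichromatic number. A triangle-free graph $G$ has cochromatic number at least $\chi(G)/2$, and $\vec\chi$ does not increase when passing to subgraphs. So this question has a negative answer as well.

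\begin{corollary}
There are graphs of arbitrarily large cochromatic number all of whose subgraphs have dichromatic number at most $4$.
\end{corollary}

Our method does not decide the two remaining values $k=3$ and $k=4$ in Conjecture~\ref{ENL}. It spends one colour on the acyclic set and three on the rest, because the steps of $T$ require $d<p/2$, and then $C(p,d)$ is not bipartite.

\begin{problem}
Are there graphs of arbitrarily large chromatic number all of whose orientations have dichromatic number at most $3$, or even at most $2$?
\end{problem}

\end{document}
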